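\documentclass[11pt,a4paper]{amsart}

\usepackage{amsfonts, amsmath, amssymb, enumitem, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Ent}{\mathrm{H}}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\Cost}{Cost}

\title[Algebraic factors of Bernoulli shifts]{Algebraic factors of Bernoulli shifts over strongly treeable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary~37A35; Secondary~37A20, 46L10}

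\begin{document}

\begin{abstract}
    We prove that, over a strongly treeable group $\Gamma$, every faithful quotient of a Bernoulli shift $K^{\Gamma}$ by a closed invariant subgroup is again a Bernoulli shift.
    In particular, the Ornstein--Weiss factor $K^{\Gamma}/K$ is Bernoulli for closed surface groups.
    The proof rests on a characterization of Bernoulli shifts by commuting conditional expectations.
\end{abstract}

\maketitle

\renewcommand{\thethm}{\Alph{thm}}
\section*{Introduction}

Let $\Gamma$ be a countably infinite group and $K$ a compact metrizable group.
The shift action of $\Gamma$ on $K^{\Gamma}$, with the Haar measure, is a Bernoulli shift.
An \emph{algebraic factor} of it is an action $\Gamma\curvearrowright K^{\Gamma}/N$, where $N$ is a closed shift-invariant subgroup, not necessarily normal.
The basic example is the quotient $K^{\Gamma}/K$ by the constant configurations.
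Ornstein \cite{Or70} has proved that all factors of Bernoulli shifts over $\mathbb{Z}$ are Bernoulli, and Ornstein and Weiss \cite{OW87} have extended this theory to amenable groups.
For non-amenable groups, already $K^{\Gamma}/K$ may fail to be Bernoulli.
This leads to two questions.
\begin{enumerate}
    \item For which groups $\Gamma$ is $K^{\Gamma}/K$ isomorphic to a Bernoulli shift?
    \item Is there a non-amenable group over which Ornstein's factor theorem holds for all algebraic factors?
\end{enumerate}

The first question comes from the work of Meesschaert, Raum, and Vaes \cite{MRV13}.
Ornstein and Weiss \cite{OW87} have found that, for the free group $\mathbb{F}_2$ and $K=\mathbb{Z}/2\mathbb{Z}$, the quotient is the full $4$-shift.
In the opposite direction, the cohomology computations of Popa and Sasyk \cite{PS07} and Popa \cite{Po06, Po08} show that the quotient is not Bernoulli when $\Gamma$ has property (T), or is the product of an infinite group and a non-amenable group.
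Meesschaert, Raum, and Vaes have shown that it is Bernoulli when $\Gamma$ is a free product of finitely many infinite amenable groups.
Later, Gaboriau and Seward \cite{GS19} have bounded its sofic entropy, for a finite field $K$, in terms of the first $\ell^2$-Betti number and the cost.
To our knowledge, all non-amenable groups with a positive answer so far have been free products, and none of them has been one-ended.

A group is \emph{strongly treeable} if each of its free probability measure preserving actions has a treeable orbit equivalence relation.
Free groups and free products of amenable groups have this property \cite{Ga00}.
Conley, Gaboriau, Marks, and Tucker-Drob \cite{CGMT21} have established it for surface groups, for all finitely generated groups with a planar Cayley graph, and for finitely generated elementarily free groups.
We answer the first question for this whole class.

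\begin{thm}\label{mainA}
    Let $\Gamma$ be an infinite strongly treeable group and $K$ a non-trivial compact metrizable group.
    Then $\Gamma\curvearrowright K^{\Gamma}/K$ is isomorphic to the Bernoulli shift with base entropy $\Cost(\Gamma)\log|K|$.
    In particular, if $\Gamma$ is the fundamental group of a closed orientable surface of genus $g\ge1$, then $K^{\Gamma}/K\cong(K^{2g-1})^{\Gamma}$.
\end{thm}

We do not prove the converse, so a complete description of the groups in the first question remains open.

We now turn to the second question.
Bowen \cite{Bo20} has asked whether a Bernoulli shift over a free group has a non-Bernoulli factor.
In view of Popa's examples, algebraic factors are the natural candidates.
The next theorem rules them out, and answers the second question affirmatively.
It appears to be new even for $\mathbb{F}_2$.

\begin{thm}\label{mainB}
    Let $\Gamma$ be an infinite strongly treeable group.
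    Then each of the following actions is isomorphic to a Bernoulli shift whenever it is faithful.
    \begin{enumerate}
        \item The action on $K^{\Gamma}/N$, where $K$ is a compact metrizable group and $N<K^{\Gamma}$ is a closed shift-invariant subgroup.
        \item The factor of $(L,\lambda)^{\Gamma}$ given by the sets invariant under the diagonal action of an arbitrary group of automorphisms of $(L,\lambda)$.
    \end{enumerate}
\end{thm}

Faithfulness is necessary for a non-trivial action to be Bernoulli.
For the non-trivial actions above, it is automatic if $\Gamma$ has no non-trivial finite normal subgroup.
By Pontryagin duality, we obtain isomorphisms between group von Neumann algebras.

\begin{cor}\label{mainC}
    Let $\Gamma$ be an infinite strongly treeable group without non-trivial finite normal subgroups, and let $P$ be a non-zero submodule of a countable free $\mathbb{Z}\Gamma$-module.
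    Then $\Gamma\curvearrowright\hat{P}$ is measurably isomorphic to $\Gamma\curvearrowright\mathbb{T}^{\Gamma}$, and hence $L(P\rtimes\Gamma)\cong L(\mathbb{Z}\wr\Gamma)$.
\end{cor}

Only one feature of these factors is used: they are stable under integrating out a single coordinate.
All the results above follow from an abstract characterization.

\begin{thm}\label{mainD}
    Let $\Gamma$ be an infinite strongly treeable group.
    A faithful action $\Gamma\curvearrowright(X,\mu)$ is isomorphic to a Bernoulli shift if and only if there are commuting conditional expectations $(D_v)_{v\in\Gamma}$ on $L^2(X)$ such that $gD_vg^{-1}=D_{gv}$, the functions fixed by all but finitely many $D_v$ are dense, and only the constants are fixed by every $D_v$.
\end{thm}

The proof has two parts.
First, given a treeing on an auxiliary action $Y$, we reveal $X$ along balls of increasing radius in the tree.
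At each radius the new information is conditionally independent from ball to ball, and it follows that $Y\times X$ is the product of $Y$ and a Bernoulli shift.
Second, we remove $Y$.
For this we erase coordinates of $X$ at sparse marked sites, and exchange the erased information for a copy of $Y$.

Section 1 collects the facts on treeings and Bernoulli extensions that we need.
Section 2 carries out the first part of the proof.
Section 3 carries out the second part, proves Theorem \ref{mainD}, and derives Theorems \ref{mainA} and \ref{mainB} and Corollary \ref{mainC}.

\tableofcontents

\renewcommand{\thethm}{\thesection.\arabic{thm}}
\section{Preliminaries}

\subsection{Notations}

The group $\Gamma$ is always countably infinite, with identity $e$.
Probability spaces are standard, actions preserve the measure, and null sets are ignored.
We denote a space by a Roman letter and its $\sigma$-algebra by the corresponding calligraphic letter, and we identify factors with invariant $\sigma$-algebras.
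A conditional expectation is regarded as an orthogonal projection on $L^2$, and $1_C$ also denotes multiplication by the indicator function of $C$.
A product of countably many commuting conditional expectations is the conditional expectation onto the intersection of their $\sigma$-algebras.

An \emph{observable} is a measurable map $\xi$ into a standard Borel space.
It is \emph{finite} if its range is finite.
We put $\xi_g(x)=\xi(g^{-1}x)$ for $g\in\Gamma$.
For $\sigma$-algebras $\A$ and $\Y$, the entropy $\Ent(\A\mid\Y)\in[0,\infty]$ is the supremum of the conditional Shannon entropies $\Ent(\xi\mid\Y)$ over all finite $\A$-measurable observables $\xi$.
The entropy of an observable or of a probability space is defined in the same way.

The \emph{Bernoulli shift} with base $(L,\lambda)$ is the action $(gx)_v=x_{g^{-1}v}$ on $(L,\lambda)^{\Gamma}$.
Over any countably infinite group, Bernoulli shifts whose bases have equal entropy are isomorphic (\cite{Bo12, Se22}).
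We may therefore write $\B(h)$ for the Bernoulli shift with base entropy $h\in[0,\infty]$, and we have $\B(h)\times\B(h')\cong\B(h+h')$.

\subsection{Treeings}

A \emph{treeing} of a free action $\Gamma\curvearrowright(Y,\nu)$ is a measurable family $(T_y)_{y\in Y}$ of trees with vertex set $\Gamma$ such that $T_{gy}=gT_y$.
Thus $\Gamma$ is strongly treeable if and only if every free action has a treeing.
In that case, by \cite{Ga00, Ga02}, every treeing satisfies
\[\frac12\int_Y\deg_{T_y}(e)\,d\nu(y)=\Cost(\Gamma)=1+\beta_1^{(2)}(\Gamma).\]
This number is $2g-1$ for the orientable surface group of genus $g\ge1$.

We fix a Borel linear order on $Y$.
An edge $\{u,v\}$ of $T_y$, or its midpoint, is said to be \emph{attached} to $u$ if $u^{-1}y<v^{-1}y$.
A vertex is attached to itself.
This rule is equivariant, and the mean number of edges attached to $e$ is $\Cost(\Gamma)$.

\subsection{Bernoulli extensions}

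\begin{defn}
    Let $\Y\subset\W$ be invariant $\sigma$-algebras.
    We call $\W$ a \emph{Bernoulli extension of $\Y$ with entropy $h$} if there is an observable $\eta$ with $\Ent(\eta)=h$ such that the family $(\eta_g)_{g\in\Gamma}$ is i.i.d., is independent of $\Y$, and generates $\W$ together with $\Y$.
    Equivalently, $W\cong Y\times\B(h)$ by an isomorphism that is the identity on $Y$.
\end{defn}

\begin{rem}\label{rem:chain}
    Let $\W_0\subset\W_1\subset\cdots$ be a finite or infinite chain in which $\W_n$ is a Bernoulli extension of $\W_{n-1}$ with entropy $h_n$, given by $\eta^{(n)}$.
    Then $\bigvee_n\W_n$ is a Bernoulli extension of $\W_0$ with entropy $\sum_nh_n$, given by $\eta=(\eta^{(n)})_n$.
    If $\W_0$ is free and ergodic, then so is each $\W_n$.
\end{rem}

\begin{thm}[\cite{Bo14, EL10}]\label{thm:invariance}
    Let $\Gamma\curvearrowright Y$ be a free ergodic action with a treeing.
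    If $\W$ is a Bernoulli extension of $\Y$ with entropy $h$ and also with entropy $h'$, then $h=h'$.
\end{thm}
\begin{proof}
    Treeable equivalence relations are sofic \cite{EL10}.
    Bowen's sofic entropy is an isomorphism invariant of class-bijective extensions of a sofic groupoid, and for a Bernoulli extension with finite base it equals the entropy of the base \cite[Theorem 12.1]{Bo14}.
    This gives the result when $h$ and $h'$ are finite.
    If $h<h'=\infty$, then
    \[Y\times\B(h+1)\cong Y\times\B(\infty)\times\B(1)\cong Y\times\B(\infty)\cong Y\times\B(h)\]
    over $Y$, which contradicts the finite case.
\end{proof}

We use the following special case of Thouvenot's relative isomorphism theory.
Its hypothesis implies that the process is ergodic and relatively very weak Bernoulli.

\begin{thm}[\cite{Th75}, see also \cite{Ki84}]\label{thm:Thouvenot}
    Let $S$ be an automorphism of a probability space, and $\Y$ an $S$-invariant $\sigma$-algebra on which $S$ is ergodic and has finite entropy.
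    Let $\xi$ be a finite observable such that $(\xi\circ S^n)_{n\in\mathbb{Z}}$ are conditionally independent over $\Y$.
    Then there is an observable $\eta$ with $\Ent(\eta)=\Ent(\xi\mid\Y)$ such that $(\eta\circ S^n)_{n\in\mathbb{Z}}$ is i.i.d., is independent of $\Y$, and satisfies
    \[\Y\vee\sigma(\eta\circ S^n:n\in\mathbb{Z})=\Y\vee\sigma(\xi\circ S^n:n\in\mathbb{Z}).\]
\end{thm}

We transfer this to $\Gamma$ through an ergodic element of the full group, following Bowen \cite{Bo12}.

\begin{lem}\label{lem:field}
    Let $\Y$ be a free ergodic factor of an action $\Gamma\curvearrowright Z$, and $\A\subset\Z$ a $\sigma$-algebra whose translates $(g\A)_{g\in\Gamma}$ are conditionally independent over $\Y$.
    Then $\Y\vee\bigvee_gg\A$ is a Bernoulli extension of $\Y$ with entropy $\Ent(\A\mid\Y)$.
\end{lem}
\begin{proof}
    Suppose first that $\A$ is generated by a finite observable $\xi$.
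    The full group of $\Gamma\curvearrowright Y$ contains an ergodic element $S$ (\cite[Theorem 3.5]{Ke10}).
    By Dye's theorem we may take $S$ conjugate to an odometer, so that it has zero entropy.
    By freeness, there are unique measurable maps $c_n\colon Y\to\Gamma$ with $S^ny=c_n(y)^{-1}y$, and the elements $c_n(y)$, $n\in\mathbb{Z}$, are distinct.
    We lift $S$ to $Z$ by $S^nz=c_n(y)^{-1}z$, where $y$ denotes the image of $z$.
    Since $\xi(S^nz)=\xi_{c_n(y)}(z)$, Theorem \ref{thm:Thouvenot} applies and provides $\eta$.

    Fix $y$, and partition $\Gamma$ by putting $g$ and $k$ in the same class when $g^{-1}y$ and $k^{-1}y$ lie in the same $S$-orbit.
    The class of $g$ is $\{gc_n(g^{-1}y):n\in\mathbb{Z}\}$, and every observable $\theta$ satisfies
    \[\theta(S^ng^{-1}z)=\theta_{gc_n(g^{-1}y)}(z).\]
    Hence, conditionally on $y$ and for each class $I$, the families $(\eta_k)_{k\in I}$ and $(\xi_k)_{k\in I}$ determine each other, and the former is i.i.d.\ with the law of $\eta$.
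    Distinct classes give conditionally independent families, because this holds for $\xi$.
    Thus $\eta$ has the required properties.

    In general, take finite observables $\xi^{(n)}$ whose $\sigma$-algebras increase to $\A$, with $\xi^{(0)}$ constant.
    Put $\W_n=\Y\vee\sigma(\xi^{(n)}_g:g\in\Gamma)$.
    The pairs $(\xi^{(n-1)}_g,\xi^{(n)}_g)$, $g\in\Gamma$, are conditionally independent over $\Y$.
    Therefore the $\xi^{(n)}_g$ are conditionally independent over $\W_{n-1}$, and
    \[\Ent(\xi^{(n)}\mid\W_{n-1})=\Ent(\xi^{(n)}\mid\Y)-\Ent(\xi^{(n-1)}\mid\Y).\]
    Now apply the first case to each step and use Remark \ref{rem:chain}.
\end{proof}

\section{Local structures}

\subsection{Definition and examples}

The following notion abstracts the Hoeffding projections of a product measure.

\begin{defn}
    A \emph{local structure} on an action $\Gamma\curvearrowright Z$ is a family $(D_v)_{v\in\Gamma}$ of conditional expectations on $L^2(Z)$ such that
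    \begin{enumerate}
        \item $D_uD_v=D_vD_u$ for all $u,v\in\Gamma$;
        \item $gD_vg^{-1}=D_{gv}$ for all $g,v\in\Gamma$;
        \item the functions fixed by all but finitely many $D_v$ are dense in $L^2(Z)$.
    \end{enumerate}
    For $A\subset\Gamma$, we put $E_A=\prod_{v\notin A}D_v$, and write $\Z(A)$ for the $\sigma$-algebra onto which $E_A$ projects.
    The invariant $\sigma$-algebra $\Z(\emptyset)$ is called the \emph{base}.
    An action is \emph{local} if it has a local structure with trivial base.
\end{defn}

We have $g\Z(A)=\Z(gA)$, and $E_A\to1$ strongly as the finite set $A$ increases to $\Gamma$.
The identity $E_AE_B=E_{A\cap B}$ says that $\Z(A)$ and $\Z(B)$ are conditionally independent over $\Z(A\cap B)$.
If the base is trivial, then pairwise disjoint sets give mutually independent $\sigma$-algebras.
In particular, a local action is mixing, and its kernel is finite unless the space is a point.

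\begin{rem}\label{rem:restrict}
    Let $\W\subset\Z$ be an invariant $\sigma$-algebra such that every $D_v$ maps $L^2(\W)$ into itself.
    Then $D_v$ commutes with the conditional expectation onto $\W$, and $E_Af\in L^2(\W)$ for $f\in L^2(\W)$.
    Hence the restrictions of the $D_v$ form a local structure on $W$, with base $\W\cap\Z(\emptyset)$.
\end{rem}

\begin{exam}\label{exam:local}
    A Bernoulli shift $(L,\lambda)^{\Gamma}$ is local, with $D_v$ the integration over the coordinate $v$.
    These operators commute with the diagonal action of every automorphism of $(L,\lambda)$.
    On $K^{\Gamma}$, the operator $D_v$ is an average of left translations, so it commutes with the right translation by every element of $K^{\Gamma}$.
    By Remark \ref{rem:restrict}, all the actions in Theorem \ref{mainB} are local.
\end{exam}

\subsection{Balls in a tree}

Let $T$ be a countable tree with at least one edge, in which every edge has length $1$.
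For $r\in\{0,\frac12,1,\frac32,\ldots\}$, let $C_r$ be the set of vertices if $r$ is an integer, and the set of midpoints of edges otherwise.
For $c\in C_r$, let $V(c,r)$ be the set of vertices at distance at most $r$ from $c$.

The next lemma is a probabilistic counterpart of the fact that ideals in the group algebra of a free group over a field are free modules.
See \cite{Co64} for that circle of ideas, and \cite{AD23} for a geometric treatment by means of balls.

\begin{lem}\label{lem:tree}
    On a probability space, let $\F(A)$ be $\sigma$-algebras indexed by the finite sets $A$ of vertices of $T$, and increasing in $A$.
    Assume that $\F(\emptyset)$ is trivial, and that $\F(A)$ and $\F(B)$ are always conditionally independent over $\F(A\cap B)$.
    For infinite $A$, let $\F(A)$ be the join over its finite subsets.
    Put $\F_r=\bigvee_{c\in C_r}\F(V(c,r))$, and let $\F_{-1/2}$ be trivial.

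    Then $\F_{r-1/2}\subset\F_r$, and the $\sigma$-algebras $\F(V(c,r))$, $c\in C_r$, are conditionally independent over $\F_{r-1/2}$.
\end{lem}
\begin{proof}
    The inclusion holds because $V(c',r-\frac12)\subset V(c,r)$ when $d(c,c')=\frac12$.
    For the independence we may assume that $T$ is finite.
    Indeed, the general case follows by exhausting $T$ with finite subtrees and applying the martingale convergence theorem.

    Fix a vertex $o$.
    A \emph{label} is a pair $\lambda=(c,s)$ with $s\le r$ and $c\in C_s$.
    Its \emph{radius} is $s$, its \emph{height} is $\ell(\lambda)=d(o,c)+s$, and we write $V_{\lambda}=V(c,s)$.
    For $s>0$, its \emph{parents} are the labels $(c',s-\frac12)$ with $d(c,c')=\frac12$.
    A label of radius $0$ has no parents.
    Let $\F^-_{\lambda}\subset\F(V_{\lambda})$ be the join of $\F(V_{\lambda'})$ over the parents $\lambda'$ of $\lambda$.

    We order the labels by increasing height, then by increasing radius, and then arbitrarily.
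    Every label comes after its parents.
    We claim that $\F(V_{\lambda})$ is conditionally independent, over $\F^-_{\lambda}$, from the join of $\F(V_{\lambda'})$ over all earlier labels $\lambda'$.

    Every $v\in V_{\lambda}$ satisfies $d(o,v)\le\ell(\lambda)$.
    Let $t_{\lambda}\subset V_{\lambda}$ be the set where equality holds, that is,
    \[t_{\lambda}=\{v: c\in[o,v]\text{ and }d(c,v)=s\}.\]
    We need two observations.
    \begin{enumerate}[label=(\alph*)]
        \item \emph{If $\lambda'=(c',s')$ is earlier than $\lambda$ and $V_{\lambda'}$ meets $t_{\lambda}$, then $V_{\lambda'}$ is contained in the ball of a parent of $\lambda$.}

        Take $v\in V_{\lambda'}\cap t_{\lambda}$.
        Then $\ell(\lambda')\ge d(o,v)=\ell(\lambda)$.
        Hence the heights are equal, $v\in t_{\lambda'}$, and $s'\le s$.
        Both $c$ and $c'$ lie on $[o,v]$, so $d(c,c')=s-s'$.
        This number is positive since $\lambda'\ne\lambda$.
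        If $c''$ is the point of $[c,c']$ at distance $\frac12$ from $c$, then $V_{\lambda'}\subset V(c'',s-\frac12)$.

        \item \emph{The set $V_{\lambda}\setminus t_{\lambda}$ is empty or contained in the ball of a parent of $\lambda$.}

        It is empty if $s=0$, so let $s>0$.
        Choose $c'$ at distance $\frac12$ from $c$, on $[c,o]$ if $c\ne o$ and arbitrarily otherwise.
        Let $v\in V_{\lambda}\setminus t_{\lambda}$.
        If $c\notin[o,v]$, then $d(c',v)=d(c,v)-\frac12$.
        Otherwise $d(c,v)<s$, and hence $d(c,v)\le s-1$ because $s-d(c,v)$ is an integer.
        In both cases $v\in V(c',s-\frac12)$.
    \end{enumerate}
    Let $O$ be the union of the earlier balls that miss $t_{\lambda}$.
    By (a), all the earlier $\sigma$-algebras are contained in $\F(O)\vee\F^-_{\lambda}$.
    By (b), we have $\F(O\cap V_{\lambda})\subset\F^-_{\lambda}$.
    If $f$ and $f'$ are bounded and measurable for $\F(O)$ and $\F^-_{\lambda}$ respectively, then
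    \[\mathbb{E}[ff'\mid\F(V_{\lambda})]=f'\,\mathbb{E}[f\mid\F(O\cap V_{\lambda})]\]
    is $\F^-_{\lambda}$-measurable.
    This proves the claim.

    Choose an observable $\omega_{\lambda}$ generating $\F(V_{\lambda})$ for each label.
    By the claim, the conditional law of $\omega_{\lambda}$ given the earlier observables depends only on those of its parents.
    Thus $(\omega_{\lambda})_{\lambda}$ has the same law as a family defined recursively by
    \[\omega_{\lambda}=\varphi_{\lambda}\bigl((\omega_{\lambda'})_{\lambda'\text{ a parent of }\lambda},\,u_{\lambda}\bigr),\]
    where the $\varphi_{\lambda}$ are measurable and the $u_{\lambda}$ are independent and uniform on $[0,1]$.
    In this model, the observables of radius less than $r$ depend only on the $u_{\lambda}$ of radius less than $r$.
    Each $\omega_{\lambda}$ of radius $r$ is a function of those observables and of its own $u_{\lambda}$.
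    The conditional independence follows.
\end{proof}

\begin{prop}\label{prop:relative}
    Let $\Gamma\curvearrowright(Z,\zeta)$ have a local structure whose base $\Y$ is free, ergodic, and has a treeing.
    Then $\Z$ is a Bernoulli extension of $\Y$ with entropy at least $\Ent(\Z(\{e\})\mid\Y)$.
\end{prop}
\begin{proof}
    Let $(T_y)_y$ be a treeing and $\zeta=\int\zeta_y\,d\nu(y)$ the disintegration.
    Fix countably generated versions of $\Z(A)$ for the finite sets $A\subset\Gamma$.
    All of them contain $\Y$.
    Hence, for almost every $y$, they satisfy the hypotheses of Lemma \ref{lem:tree} with respect to $\zeta_y$ and $T_y$.

    For a finite set $A$, let $Y_{A,r}$ be the set of $y$ such that $A\subset V(c,r)$ in $T_y$ for some $c\in C_r$ attached to $e$.
    Let $\A_r$ be the $\sigma$-algebra generated by $\Y$ and all the sets $Y_{A,r}\cap C$ with $C\in\Z(A)$.
    Put $\Z_r=\bigvee_gg\A_r$ and $\Z_{-1/2}=\Y$.
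    Modulo $\zeta_y$, the $\sigma$-algebra $g\A_r$ is the join of $\F(V(c,r))$ over the $c\in C_r$ attached to $g$, and $\Z_r$ is $\F_r$.
    Each $c\in C_r$ is attached to exactly one element of $\Gamma$.
    By Lemma \ref{lem:tree}, we therefore have $\Z_{r-1/2}\subset\Z_r$, and the translates $g\A_r$ are conditionally independent over $\Z_{r-1/2}$.

    By Lemma \ref{lem:field} and induction on $r$, each $\Z_r$ is a Bernoulli extension of $\Z_{r-1/2}$ with entropy $\Ent(\A_r\mid\Z_{r-1/2})$.
    Since $T_y$ is connected, every finite set lies in a ball, and so $\bigvee_r\Z_r=\Z$.
    As $\A_0=\Z(\{e\})$, the conclusion follows from Remark \ref{rem:chain}.
\end{proof}

\section{Bernoullicity of local actions}

In this section, $\Gamma\curvearrowright(X,\mu)$ denotes a faithful action with a local structure $(D_v)_v$ whose base is trivial.
For strongly treeable $\Gamma$, Proposition \ref{prop:relative} already shows that $\B(\varepsilon)\times X$ is Bernoulli for every $\varepsilon>0$.
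Our task is to remove the factor $\B(\varepsilon)$.

\subsection{Markers}

We construct a non-overlapping marker in the spirit of Keane and Smorodinsky \cite{KS79}.
Its window omits its center, so that the center can be erased without destroying the marker.
No assumption on $\Gamma$ is needed here.

\begin{lem}\label{lem:period}
    Let $A\subset\Gamma$ be finite and non-empty, and $\alpha$ a finite $\X(A)$-measurable observable with $\theta=\sup_{k\ne e}\mu(\alpha=\alpha_k)<1$.
    Then
    \[\mu(\alpha_{gh}=\alpha_h\text{ for all }h\in I)\le\theta^{|I|/(4|A|^2)}\]
    for every $g\ne e$ and every finite $I\subset\Gamma$.
    In particular, any factor of $X$ for which $\alpha$ is measurable is free.
\end{lem}
\begin{proof}
    The event $\{\alpha_{gh}=\alpha_h\}$ belongs to $\X(hA\cup ghA)$ and has measure $\mu(\alpha=\alpha_{h^{-1}gh})\le\theta$.
    For each $h$, the set $hA\cup ghA$ meets $h'A\cup gh'A$ for at most $4|A|^2$ elements $h'$, including $h$ itself.
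    Hence we can choose at least $|I|/(4|A|^2)$ elements of $I$ for which these sets are pairwise disjoint, and the corresponding events are independent.
    For the last assertion, a point fixed by $g$ satisfies $\alpha_{gh}=\alpha_h$ for all $h\in\Gamma$.
\end{proof}

\begin{lem}\label{lem:marker}
    There exist a finite symmetric set $W\ni e$ and an event $M\in\X(W\setminus\{e\})$ such that the operators
    \[P_v=1-1_{vM}(1-D_v)\qquad(v\in\Gamma)\]
    have the following properties.
    \begin{enumerate}
        \item They form a local structure on $X$.
        \item Its base $\X'$ is free and ergodic.
        \item There is a finite $\X(W)$-measurable observable $\alpha$ with $\Ent(\alpha\mid\mathcal{P})>0$, where $\mathcal{P}$ is the $\sigma$-algebra onto which $P_e$ projects.
    \end{enumerate}
\end{lem}
\begin{proof}
    Step 1: the observable.
    Since $X$ is not a point and the base is trivial, we have $D_e\ne1$.
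    Hence there are a finite set $A_0$ and an event $C\in\X(A_0)$ with $C\notin\X(\Gamma\setminus\{e\})$.
    For $k\notin A_0A_0^{-1}$, the events $C$ and $kC$ are independent.
    For each of the finitely many $k\in A_0A_0^{-1}\setminus\{e\}$, faithfulness gives a finite set $A_k$ and an event $C_k\in\X(A_k)$ with $kC_k\ne C_k$.
    Put $\alpha=(1_C,(1_{C_k})_k)$.
    Then $\alpha$ is $\X(A)$-measurable for some finite set $A\ni e$, and
    \[\theta=\sup_{k\ne e}\mu(\alpha=\alpha_k)<1.\]
    Let $R$ be the set on which the conditional law of $\alpha$ given $\X(\Gamma\setminus\{e\})$ is not a point mass.
    By the choice of $C$, we have $\mu(R)>0$.

    Step 2: the marker.
    For a finite set $F\ni e$, put
    \[U=FA,\qquad W=U^{-1}U,\qquad J=\{h\in\Gamma:hA\subset W\setminus\{e\}\}.\]
    Note that $A\subset W$.
    Let $g=u^{-1}v\in W$ with $u,v\in U$.
    If $f\in F$ lies outside $uA^{-1}\cup vA^{-1}$, then $h=u^{-1}f$ and $g^{-1}h=v^{-1}f$ both belong to $J$.
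    Thus $|J\cap gJ|\ge|F|-2|A|$.

    Let $\Omega$ be the event that, for some $g\in W\setminus\{e\}$, we have $\alpha_{g^{-1}h}=\alpha_h$ for all $h\in J\cap gJ$.
    Lemma \ref{lem:period} gives
    \[\mu(\Omega)\le|F|^2|A|^2\,\theta^{(|F|-2|A|)/(4|A|^2)}.\]
    We fix $F$ so large that $\mu(\Omega)<\mu(R)$ and $2|A|/|F|<1-\theta$.
    The event $\Omega$ is a union of level sets of $(\alpha_h)_{h\in J}$.
    Hence there is a level set
    \[M=\{\alpha_h=w_h\text{ for all }h\in J\}\in\X(W\setminus\{e\})\]
    which is disjoint from $\Omega$ and satisfies $\mu(M\cap R)>0$.
    If $M$ meets $gM$, then $w_h=w_{g^{-1}h}$ for all $h\in J\cap gJ$.
    Since $M$ is disjoint from $\Omega$, it follows that
    \begin{equation}\label{eq:disjoint}
        M\cap gM=\emptyset\quad\text{for all }g\in W\setminus\{e\}.
    \end{equation}
    In particular, the sets $uM$, $u\in U$, are pairwise disjoint, and so $\mu(M)\le1/|F|$.

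    Step 3: proof of (1) and (3).
    Since $vM\in\X(\Gamma\setminus\{v\})$, the operator $P_v$ is the conditional expectation onto
    \[\{B\in\X:B\cap vM\in\X(\Gamma\setminus\{v\})\}.\]
    Let $u\ne v$.
    If $u^{-1}v\notin W$, then $1_{uM}$, $1_{vM}$, $D_u$ and $D_v$ commute with each other.
    If $u^{-1}v\in W$, then \eqref{eq:disjoint} gives
    \[(1-P_u)(1-P_v)=(1-D_u)1_{uM}1_{vM}(1-D_v)=0.\]
    In both cases $P_u$ and $P_v$ commute.
    Equivariance is clear, and the density condition follows from $D_v\le P_v$.
    This proves (1).
    The entropy $\Ent(\alpha\mid\mathcal{P})$ is the integral over $M$ of the entropy of the conditional law of $\alpha$ given $\X(\Gamma\setminus\{e\})$.
    It is positive because $\mu(M\cap R)>0$, which proves (3).

    Step 4: proof of (2).
    Let $\alpha'$ take a new value $\ast$ on $\bigcup_{u\in A}uM$ and agree with $\alpha$ elsewhere.
    We check that the restriction of $\alpha'$ to $vM$ is $\X(\Gamma\setminus\{v\})$-measurable for every $v$.
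    If $v\in A$, this restriction is constant.
    If $v\notin A$, then $\alpha$ is $\X(\Gamma\setminus\{v\})$-measurable.
    Moreover, for $u\in A$, the set $uM\cap vM$ is empty if $u^{-1}v\in W$, and belongs to $\X(\Gamma\setminus\{v\})$ otherwise.
    Hence $\alpha'$ is $\X'$-measurable.
    It is also $\X(AW)$-measurable, and
    \[\sup_{k\ne e}\mu(\alpha'=\alpha'_k)\le\theta+2|A|\mu(M)<1.\]
    By Lemma \ref{lem:period}, $X'$ is free.
    It is ergodic because $X$ is mixing.
\end{proof}

The next lemma groups the sites into blocks, in which we will later confine the markers.
We describe an operator on $L^2(Y\times X)=L^2(Y;L^2(X))$ by its value at each $y\in Y$.

\begin{lem}\label{lem:blocks}
    Let $\Gamma\curvearrowright(Y,\nu)$ be free and let $W\ni e$ be a finite symmetric set.
    Then there is $Q\subset Y$ with $\nu(Q)\ge|W^2|^{-1}$ such that, for almost every $y$, the sets $qW$ with $q\in Q(y)=\{q\in\Gamma:y\in qQ\}$ are pairwise disjoint.
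    Moreover, the operators
    \[\tilde{D}_v(y)=\begin{cases}
        \prod_{u\in vW}D_u&\text{if }v\in Q(y),\\
        1&\text{if }v\in Q(y)W\setminus Q(y),\\
        D_v&\text{if }v\notin Q(y)W
    \end{cases}\]
    form a local structure on $Y\times X$ with base $\Y$.
\end{lem}
\begin{proof}
    Take $Q$ maximal, up to null sets, subject to $Q\cap gQ=\emptyset$ for all $g\in W^2\setminus\{e\}$.
    Freeness and maximality imply that $W^2Q$ is conull, which gives the first assertion.

    The $\tilde{D}_v$ are commuting conditional expectations, and they are equivariant because $Q(gy)=gQ(y)$.
    For a finite set $A$, the operator $\tilde{D}_v$ fixes $L^2(\Y\otimes\X(A))$ whenever $v\notin AW$.
    Finally, $\prod_v\tilde{D}_v(y)=\prod_uD_u$ is the integration over $X$.
\end{proof}

\subsection{Characterization of Bernoulli shifts}

Together with Example \ref{exam:local}, the following result proves Theorem \ref{mainD}.

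\begin{thm}\label{thm:main}
    Every faithful local action of an infinite strongly treeable group is isomorphic to a Bernoulli shift.
\end{thm}
\begin{proof}
    Take $W$, $M$, $(P_v)_v$, $\X'$, $\alpha$ and $\mathcal{P}$ from Lemma \ref{lem:marker}.
    Since $X'$ is free, it has a treeing.
    Proposition \ref{prop:relative} applied to $(P_v)_v$ gives $a\in[0,\infty]$ such that
    \begin{equation}\label{eq:a}
        X\cong X'\times\B(a)\quad\text{over }X'.
    \end{equation}
    Put
    \[\varepsilon=\Ent(\alpha\mid\mathcal{P})/|W^2|\in(0,\infty),\qquad Y=\B(\varepsilon),\qquad Z=Y\times X.\]
    The action on $Z$ is mixing.
    Hence every factor of $Z$ containing $\Y$ is free and ergodic, and has a treeing.
    Take $Q$ and $(\tilde{D}_v)_v$ from Lemma \ref{lem:blocks}, and define
    \[\tilde{P}_v(y)=\begin{cases}
        P_v&\text{if }v\in Q(y),\\
        1&\text{otherwise}.
    \end{cases}\]
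    These are commuting conditional expectations, they are equivariant, and $1\otimes P_v\le\tilde{P}_v$.
    So they form a local structure on $Z$.
    Let $\X''$ be its base, so that $\Y\otimes\X'\subset\X''\subset\Z$.

    Step 1: $X''$ is Bernoulli.
    Fix $y$ and $q\in Q(y)$.
    If $v\ne q$, then $\tilde{D}_v(y)$ is a product of operators $D_u$ with $u\notin qW$, and each of them commutes with $P_q$.
    Also $\tilde{D}_q(y)\le D_q\le P_q$.
    Hence every $\tilde{D}_v$ commutes with every $\tilde{P}_q$, and so preserves $L^2(\X'')$.
    By Remark \ref{rem:restrict}, $X''$ has a local structure with base $\Y$.
    By Proposition \ref{prop:relative}, $X''$ is the product of $Y=\B(\varepsilon)$ and a Bernoulli shift.

    Step 2: $\Z$ is a Bernoulli extension of $\X''$ with some entropy $b\ge\varepsilon$.
    Define $\beta(y,x)=\alpha(x)$ for $y\in Q$, and $\beta(y,x)=\ast$ otherwise.
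    If $y\in Q$ and $v\in Q(y)\setminus\{e\}$, then $v\notin W$, and so $P_v$ fixes every function of $\alpha$.
    Thus every function of $\beta$ is fixed by all $\tilde{P}_v$ with $v\ne e$.
    Let $\tilde{\mathcal{P}}\supset\X''$ be the $\sigma$-algebra onto which $\tilde{P}_e$ projects.
    Proposition \ref{prop:relative} applied to $(\tilde{P}_v)_v$ gives the assertion, since
    \[b\ge\Ent(\beta\mid\X'')\ge\Ent(\beta\mid\tilde{\mathcal{P}})=\nu(Q)\Ent(\alpha\mid\mathcal{P})\ge\varepsilon.\]

    Step 3: comparison of $X$ and $X''$.
    The operators $1\otimes P_v$ form a local structure on $Z$ with base $\Y\otimes\X'$, and they commute with every $\tilde{P}_q$.
    Hence they restrict to a local structure on $X''$ with the same base.
    Proposition \ref{prop:relative} gives $a''\in[0,\infty]$ such that
    \begin{equation}\label{eq:a2}
        X''\cong Y\times X'\times\B(a'')\quad\text{over }Y\times X'.
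    \end{equation}
    By \eqref{eq:a2} and Step 2, $\Z$ is a Bernoulli extension of $\Y\otimes\X'$ with entropy $a''+b$.
    By \eqref{eq:a}, it is also one with entropy $a$.
    Theorem \ref{thm:invariance} yields $a=a''+b$.
    Write $b=\varepsilon+b'$ with $b'\in[0,\infty]$.
    Then
    \[X\cong X'\times\B(a)\cong\B(\varepsilon)\times X'\times\B(a'')\times\B(b')\cong X''\times\B(b').\]
    The last action is Bernoulli by Step 1.
\end{proof}

\subsection{Examples and applications}

Theorem \ref{mainB} follows at once from Example \ref{exam:local} and Theorem \ref{thm:main}.
For the other two results, it remains to identify the entropy.

\begin{cor}[Theorem \ref{mainA}]
    Let $\Gamma$ be strongly treeable and $K$ a non-trivial compact metrizable group.
    Then $K^{\Gamma}/K\cong\B(\Cost(\Gamma)\log|K|)$, where $\log|K|=\infty$ if $K$ is infinite.
\end{cor}
\begin{proof}
    If $g\ne e$ fixes $xK$, then $x_v^{-1}x_{g^{-1}v}$ does not depend on $v$.
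    Infinitely many of these variables are independent and Haar distributed, so this event is null.
    Thus the action is faithful, and $K^{\Gamma}/K\cong\B(h)$ for some $h$.

    Take a treeing $(T_y)_y$ of $Y=\B(1)$.
    For each $y$, consider the increments $x_ux_v^{-1}$, where $\{u,v\}$ runs over the edges of $T_y$ and is attached to $u$.
    Since $T_y$ has no cycles, they are independent and Haar distributed.
    Since $T_y$ is connected, they determine $xK$.
    Let $\A$ be the $\sigma$-algebra on $Y\times K^{\Gamma}/K$ generated by $\Y$ and the increments along the edges attached to $e$.
    By Lemma \ref{lem:field}, $Y\times K^{\Gamma}/K$ is a Bernoulli extension of $Y$ with entropy $\Ent(\A\mid\Y)=\Cost(\Gamma)\log|K|$.
    By Theorem \ref{thm:invariance}, this number is $h$.
\end{proof}

\begin{exam}
    The triangle group $\Gamma=\langle s,t\mid s^2,t^3,(st)^7\rangle$ is strongly treeable by \cite{CGMT21}, and has cost $43/42$.
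    Hence the quotient of the uniform shift $\{0,1\}^{\Gamma}$ by the global flip is the Bernoulli shift with base entropy $\frac{43}{42}\log2$.
\end{exam}

\begin{lem}\label{lem:lower}
    Let $\Gamma$ be strongly treeable and suppose that $X\cong\B(h)$.
    Then $h\ge\Ent(\X(W))/|W^2|$ for every finite symmetric set $W\ni e$.
\end{lem}
\begin{proof}
    Apply Lemma \ref{lem:blocks} to $Y=\B(1)$.
    For $C\in\X(W)$, the function $1_{Q\times C}$ is fixed by all $\tilde{D}_v$ with $v\ne e$.
    By Proposition \ref{prop:relative}, $Y\times X$ is a Bernoulli extension of $Y$ with entropy at least $\nu(Q)\Ent(\X(W))$.
    By Theorem \ref{thm:invariance}, that entropy is $h$.
\end{proof}

\begin{cor}[Corollary \ref{mainC}]
    Let $\Gamma$ be strongly treeable without non-trivial finite normal subgroups, and let $0\ne P\subset\bigoplus_{\mathbb{N}}\mathbb{Z}\Gamma$ be a submodule.
    Then $\hat{P}\cong\B(\infty)\cong\mathbb{T}^{\Gamma}$ as measure preserving actions, and $L(P\rtimes\Gamma)\cong L(\mathbb{Z}\wr\Gamma)$.
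\end{cor}
\begin{proof}
    The action $X=\hat{P}=(\mathbb{T}^{\mathbb{N}})^{\Gamma}/P^{\perp}$ is local and non-trivial.
    Its kernel is a finite normal subgroup, and hence it is faithful.
    Thus $X\cong\B(h)$ for some $h$.
    A non-zero element of $P$ is a character which is $\X(W)$-measurable for some finite symmetric set $W\ni e$, and is Haar distributed on $\mathbb{T}$.
    Therefore $\Ent(\X(W))=\infty$, and $h=\infty$ by Lemma \ref{lem:lower}.
    The last assertion follows from $L(P\rtimes\Gamma)=L^{\infty}(\hat{P})\rtimes\Gamma$.
\end{proof}

\end{document}
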